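# Pseudospectral Shattering on Spectral Curves and Multiparameter Diagonalization in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes all eigenvalues and eigenvectors of an arbitrary $k$-parameter eigenvalue problem, with backward error $\varepsilon$ in the original coefficients, in time nearly linear in the number $N$ of eigenvalues. For $k$ pencils of size $n$, where $N=n^k$, it takes $N\,T_{\rm MM}(n)\log^{O(1)}(N/\varepsilon)$ operations on numbers of $O(\log(N/\varepsilon))$ bits. Here $T_{\rm MM}$ is the cost of matrix multiplication. By comparison, reducing to a single pencil and applying the algorithm of Demmel, Dumitriu, and Schneider costs $T_{\rm MM}(N)$. The parameters may enter polynomially, so the algorithm also solves systems of polynomial equations. For any $k$ equations of degree $d$, it finds all $N=d^k$ roots of a system within any prescribed distance $N^{-O(1)}$ of the input in $N^{1+o(1)}$ bit operations. This exponent is optimal. The proof shows that a random perturbation shatters the pseudospectrum along the algebraic curve defined by all but one of the equations, so that the curve can be searched with a nearly linear number of discs.

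**Keywords:** Multiparameter eigenvalue problem, polynomial system, diagonalization, pseudospectra

**AMS MSC2020 Codes:** 15A22, 65F15, 65H10, 65Y20

## 1 Introduction

### 1.1 The Multiparameter Eigenvalue Problem

Let $x=(x_0,\dots,x_k)$. For $1\le i\le k$, let $P_i(x)$ be an $n_i\times n_i$ matrix whose entries are complex forms of degree $d_i$. The multiparameter eigenvalue problem asks for points $[x]\in\mathbb P^k$ and nonzero vectors $v_i$ such that
$$P_1(x)v_1=0,\quad\dots,\quad P_k(x)v_k=0. \tag{1.1}$$
We call $[x]$ an *eigenvalue* and $(x,v_1,\dots,v_k)$ an *eigenpair*. The eigenpair is *normalized* if $\|x\|_\infty=\|v_i\|_2=1$. A generic problem has
$$N=\prod_{i=1}^k n_id_i$$
eigenvalues. A particular one may have multiple eigenvalues or infinitely many.

Three special cases have large literatures. When $k=d_1=1$, (1.1) is the generalized eigenvalue problem for a matrix pencil. When all $d_i=1$, it is the problem of Atkinson [1], which arises from separation of variables. When all $n_i=1$, it is an arbitrary square system of polynomial equations.

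### 1.2 Global Eigensolvers

For one linear parameter, there are fast algorithms with guarantees on every input. Banks, Garza-Vargas, Kulkarni, and Srivastava [2] showed that a small random perturbation shatters the pseudospectrum of a matrix, and used this to diagonalize in nearly matrix multiplication time. Demmel, Dumitriu, and Schneider [10], whose paper is our starting point, did the same for all pencils, including singular ones, in $O(\log^2(n/\varepsilon)T_{\rm MM}(n))$ exact operations. In nearly cubic time, Colbrook has since obtained deterministic shattering [7] and a Schur decomposition with logarithmic precision [8].

For $k\ge2$, the main approaches are the following.

1. **Reduction to one parameter.** Operator determinants [1] turn a linear problem into pencils of size $N$, and resultants treat polynomial problems similarly [15]. Even with [10], diagonalizing the result costs $T_{\rm MM}(N)\ge N^2$. The backward error then refers to the large pencil, whose perturbations need not come from any problem (1.1). Noferini and Townsend [21] and Graf and Townsend [14] showed that such reductions can worsen conditioning exponentially in $k$.
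2. **Exact elimination.** The Kronecker solver [13], as accelerated by van der Hoeven and Lecerf [19], solves sufficiently generic dense polynomial systems in time nearly quadratic in $N$. Over $\mathbb Q$, its exact output already has quadratic size in general.
3. **Homotopy continuation.** For Gaussian random systems, Beltrán and Pardo [4] find all roots in average time nearly linear in $N$ and polynomial in the input size. For an arbitrary system perturbed by noise of size $\varepsilon$, the bound of Bürgisser and Cucker [5] for one root is polynomial in $1/\varepsilon$. See [6] for further average-case results and [22] for homotopies adapted to (1.1).

There are also contour methods [16] and fast iterations for definite problems [11]. To our knowledge, no earlier method solves every instance of (1.1) at a cost that is both nearly linear in $N$ and polylogarithmic in $1/\varepsilon$.

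### 1.3 Spectral Curves and Random Perturbations

After a perturbation, the first $k-1$ equations of (1.1) define a smooth curve in $\mathbb P^k$. The last equation is a one-parameter eigenvalue problem on this *spectral curve*. We show that all relevant resolvents are polynomially bounded away from $O(kN)$ special points of the curve. We then lift square grids to the curve and cover it by discs whose radii are comparable to their distance from the special points. Only $O(kN)$ discs are needed at each scale, and each is found with polylogarithmically many matrix products. Condition numbers affect the precision, the degree of the local approximations, and the number of scales, in each case only logarithmically.

Several ingredients have precedents.

- The strategy of perturbing first and then searching over a grid comes from [2, 10].
- Adding one equation at a time along a curve is the outer loop of [13] and of regeneration [18].
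- Our covering is related to Weyl's subdivision method [25] and to the doubling coverings of Friedland and Yomdin [12].
- High-order predictors are used for path tracking in [24].
- Bounds on expected condition numbers through areas appear in [3, 23].
- The evaluation scheme in Section 5.2 is a multivariate form of one due to Moroz [20].

### 1.4 Multiparameter Diagonalization

Put $n=\max n_i$ and $\|P_i\|=\max_{\|x\|_\infty\le1}\|P_i(x)\|_2$. Let $T_{\rm ev}$ be the cost of evaluating all the $P_i$ and their first partial derivatives at one point.

**Theorem 1.1.** *Let $\|P_i\|\le1$ and $n_id_i\ge2$ for all $i$, and let $0<\varepsilon\le\frac12$. There is a randomized algorithm with the following properties.*

1. *It draws a problem $\widetilde P$ of the same sizes and degrees with $\|\widetilde P_i-P_i\|\le\varepsilon$. Almost surely, $\widetilde P$ has exactly $N$ eigenvalues.*
2. *With probability at least $1-\varepsilon$ it returns, for each of these eigenvalues, a tuple within $\varepsilon/N$ of a corresponding normalized eigenpair of $\widetilde P$. Otherwise it reports failure.*
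3. *It performs at most*
$$N\,\big(T_{\rm MM}(n)+T_{\rm ev}\big)\log^{O(1)}(N/\varepsilon)$$
*operations on numbers of $O(\log(N/\varepsilon))$ bits.*

All implied constants are absolute, and in particular independent of $k$. No regularity or definiteness is assumed.

**Corollary 1.2.** *Any linear $k$-parameter problem with $n\times n$ coefficients, $n\ge2$, can be solved in this sense in $n^k\,T_{\rm MM}(n)\log^{O(1)}(n^k/\varepsilon)$ operations.*

**Corollary 1.3.** *Fix $c\ge1$. Let $f_1,\dots,f_k$ be forms of degree $d\ge2$ in $k+1$ variables, each given by a coefficient vector of $\ell^1$ norm at most one, and let $N=d^k$. The system can be solved in the sense of Theorem 1.1, with $\varepsilon=N^{-c}$, in $N^{1+o(1)}$ bit operations as $N\to\infty$, uniformly in $k$ and $d$.*

### 1.5 Complexity and Numerical Stability

Up to logarithms, Theorem 1.1 spends on each eigenvalue what it costs to evaluate the matrices $P_i(x)$ and factor them once. If $T_{\rm MM}(n)=n^\omega$, Corollary 1.2 replaces the exponent $k\omega$ by $k+\omega$. This is an improvement for every $k\ge3$, and for $k=2$ unless $\omega=2$. For $k=1$ it is slower than [10] by a factor of $n$. The exponent in Corollary 1.3 is optimal because the output has $N$ points.

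The guarantee is of mixed forward-backward type: all $N$ outputs approximate the eigenpairs of a single nearby problem. The precision $O(\log N+\log(1/\varepsilon))$ has no term of the form $k\log(1/\varepsilon)$. Eigenvalues of the input itself are recovered to an accuracy governed by their own condition numbers (Theorem 5.2).

### 1.6 Outline

1. Section 2 fixes the model of computation and proves two analytic lemmas.
2. Section 3 proves shattering on spectral curves (Theorem 3.6).
3. Section 4 presents and analyzes the search of one curve (Theorem 4.5).
4. Section 5 proves the main results and the forward error bound.

## 2 Background

### 2.1 Notation and Black-Box Assumptions

Write $m_i=n_id_i$ and order the equations so that $m_k$ is largest. Set
$$d=\max d_i,\qquad N_r=m_1\cdots m_r,\qquad Q=N/\varepsilon .$$
Then $2^k,n,d\le N$. Unless marked otherwise, vectors carry the Euclidean norm and matrices the spectral norm. Tuples of these are measured by the Euclidean norm of all their entries. The open disc with center $t$ and radius $\rho$ is $D(t,\rho)$.

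We work on a random access machine with fixed-point numbers having $C\log Q$ bits on each side of the binary point, where $C$ is a large absolute constant. We assume two subroutines.

- Two $n\times n$ matrices can be multiplied in $T_{\rm MM}(n)\ge n^2$ operations with a normwise loss of $O(\log n)$ bits. This allows fast matrix multiplication [9].
- The $P_i$ and their first partial derivatives can be evaluated to working accuracy in $T_{\rm ev}$ operations at any $x$ with $\|x\|_\infty\le1$. Other points are handled by homogeneity.

Random numbers have continuous distributions in the analysis. The algorithm draws only their leading digits, and the truncation counts as rounding error.

We use the following standard facts (see, e.g., [17]). A square polynomial system has at most as many isolated zeros as the product of its degrees. Hypersurfaces of degrees $m_1,\dots,m_r$ meeting transversally in $\mathbb P^r$ meet in $N_r$ points. In $\mathbb P^{r+1}$ they meet in a smooth connected curve of degree $N_r$, whose genus satisfies $2g-2=N_r(\sum m_i-r-2)$. By Riemann–Hurwitz, the ramification indices $e_q$ of a map of degree $N_r$ from this curve to $\mathbb P^1$ satisfy
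$$\sum_q(e_q-1)=N_r\sum_{i\le r}(m_i-1). \tag{2.1}$$

### 2.2 Correction and Interpolation

**Lemma 2.1.** *Let $B\ge2$. Let $f$ be holomorphic on the ball of radius $1/B$ about $y\in\mathbb C^s$, with values in $\mathbb C^s$. Suppose $\|f\|\le B$ there and $\|Df(y)^{-1}\|\le B$. Then for $y',y''$ in the closed ball $U$ of radius $B^{-12}$ about $y$,*
$$\|Df(y')^{-1}\|\le2B,\qquad \|I-Df(y')^{-1}Df(y'')\|\le\tfrac14,$$
$$\|y'-y''\|\le2\|Df(y)^{-1}\|\,\|f(y')-f(y'')\|.$$
*If $\|f(y)\|\le B^{-14}$, then $U$ contains a zero of $f$.*

*Proof.* Cauchy's estimate gives $\|D^2f\|\le16B^3$ on $U$, so $\|Df(y')-Df(y'')\|\le32B^{-9}$. The first two bounds follow. Hence $y'\mapsto y'-Df(y)^{-1}f(y')$ has Lipschitz constant at most $\frac14$ on $U$, which gives the third. This map sends $U$ into itself when $\|f(y)\|\le B^{-14}$. ∎

**Lemma 2.2.** *Let $1\le\sigma\le\Lambda/2$, and let $g$ be vector-valued, holomorphic, and bounded by $B$ on $|z|\le\Lambda$. If a polynomial $\widehat g$ of degree less than $K$ is within $\eta$ of $g$ at the $K$th roots of unity, then*
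$$\|\widehat g(z)-g(z)\|\le K\sigma^K\eta+4B(\sigma/\Lambda)^K\qquad(|z|\le\sigma).$$

*Proof.* The interpolant of $z^j$ is $z^{j\bmod K}$. So the exact interpolant of $g$ has error at most $\sum_{j\ge K}2B(\sigma/\Lambda)^j$. Changing the data by at most $\eta$ changes each of its $K$ coefficients by at most $\eta$. ∎

## 3 Pseudospectral Shattering on Spectral Curves

### 3.1 Preliminaries

Draw matrices $G_{ij}\in\mathbb C^{n_i\times n_i}$, vectors $b_i\in\mathbb C^{n_i}$, linear forms $\ell_0,\dots,\ell_k$, and a form $\phi(x)=\sum_j\phi_jx_j^d$. Their entries and coefficients, which we call the *random scalars*, are independent and uniform on the square $|\mathrm{Re}\,z|,|\mathrm{Im}\,z|\le\frac12$. Set
$$\widetilde P_i(x)=P_i(x)+\gamma\sum_{j=0}^kG_{ij}x_j^{d_i},\qquad\gamma=\frac{\varepsilon}{(k+1)n}. \tag{3.1}$$
Then $\|\widetilde P_i-P_i\|\le\varepsilon$. If $g$ is a vector of random scalars and $u\ne0$ and $z$ are fixed, conditioning on all but one entry of $g$ gives
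$$\Pr\big[\,|g^Tu-z|\le\eta\|u\|_\infty\big]\le\pi\eta^2. \tag{3.2}$$

We will impose the equations one at a time. Define
$$Z_r=\{[x]:\det\widetilde P_i(x)=0\ (i\le r),\ \ell_j(x)=0\ (j>r)\}\qquad(0\le r\le k),$$
$$C_r=\{[x]:\det\widetilde P_i(x)=0\ (i\le r),\ \ell_j(x)=0\ (j>r+1)\}\qquad(0\le r<k).$$
Thus $Z_k$ is the spectrum of $\widetilde P$, and the *spectral curve* $C_r$ contains both $Z_r$ and $Z_{r+1}$.

For computation we use the unknowns $y=(x,v_1,\dots,v_r)$ and the square system
$$F_r(t,y)=\Big(\phi(x)-1;\ \ \widetilde P_i(x)v_i,\ b_i^Tv_i-1\ \ (i\le r);\ \ \ell_{r+1}(x)-t\ell_0(x);\ \ \ell_j(x)\ \ (j>r+1)\Big).$$
For $r=k$ the linear forms are absent. A zero $y$ *lies over* the point $[x]$. Put
$$J_r=D_yF_r,\qquad H_r=\operatorname{diag}\big(J_r,\widetilde P_{r+1}(x)\big)\quad(r<k),\qquad H_k=J_k,$$
$$|y|_*=\max\{1,\|x\|_\infty^d,\|v_1\|,\dots,\|v_r\|\},\qquad\kappa_r(t,y)=\max\{|y|_*,\|H_r(t,y)^{-1}\|_F\}.$$
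Normalizing by a form of degree $d$ will let us bound $\|x\|_\infty^d$, and not only $\|x\|_\infty$, by a power of $Q$. Multiplying $x$ by a $d$th root of unity preserves both the zeros and $\kappa_r$. At every zero,
$$\|x\|_\infty^d\ge1/(k+1),\qquad\|v_i\|_\infty\ge1/n. \tag{3.3}$$

**Remark 3.1.** Suppose $M\ge N$ and $|t|,|y|_*\le M$. Within distance $2/d$ of $(t,y)$, the quantity $\|x\|_\infty^d$ stays below $e^2M$. By Cauchy's estimate, $F_r$, the $\widetilde P_i$, and their first two derivatives are therefore at most $M^{O(1)}$ within distance $1/d$. If also $\|J_r^{-1}\|\le M$, then Lemma 2.1 applies to $F_r(t,\cdot)$ with $B=M^{O(1)}$. We use these bounds freely.

**Lemma 3.2.** *For Lebesgue almost all values of the random scalars, the following hold for every $r$.*

1. *The equations of $Z_r$ and of $C_r$ meet transversally, and each $\widetilde P_i$ with $i\le r$ has corank one on these sets. So $|Z_r|=N_r$, and $C_r$ is a smooth connected curve of degree $N_r$.*
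2. *On $Z_r$, none of $\ell_0$, $\phi$, and $b_i^Tv_i$ vanishes, where $i\le r$ and $v_i$ spans $\ker\widetilde P_i(x)$.*
3. *At a zero of $F_r(t,\cdot)$, the matrix $J_r$ is invertible exactly when the $k$ hypersurfaces defined by $\det\widetilde P_i$ $(i\le r)$ and by the linear forms in $F_r$ are transversal at $[x]$.*

*Proof.* Fix linearly independent $\ell_j$. For each $x\ne0$, the map $(G_{ij})\mapsto(\widetilde P_1(x),\dots,\widetilde P_r(x))$ is affine and onto. Apply parametric transversality in the affine charts of the relevant projective subspace, which has dimension $r$ or $r+1$. For almost all $G_{ij}$, the map $x\mapsto(\widetilde P_i(x))_{i\le r}$ is then transversal to every product of rank strata. Corank $j$ has codimension $j^2$. If all $r$ matrices are singular and one has corank at least two, the codimension is at least $r+3$, so this does not occur. The determinant has nonzero differential in corank one. This proves 1.

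Item 2 holds because $Z_r$ and the kernels do not depend on $\ell_0$, $\phi$, or the $b_i$.

For 3, write $\operatorname{adj}\widetilde P_i(x)=v_iu_i^T$. Given $\dot x$, the equations
$$D\widetilde P_i[\dot x]v_i+\widetilde P_i\dot v_i=0,\qquad b_i^T\dot v_i=0$$
have a solution $\dot v_i$ exactly when $u_i^TD\widetilde P_i[\dot x]v_i=D(\det\widetilde P_i)[\dot x]$ vanishes, and the solution is then unique. Since $D\phi[x]=d$, the condition $D\phi[\dot x]=0$ identifies $\dot x$ with a tangent vector to $\mathbb P^k$. So $\ker J_r$ is isomorphic to the common kernel of the $k$ differentials. ∎

We ignore the exceptional null set from now on. For $r<k$, the function
$$\tau=\ell_{r+1}/\ell_0:\ C_r\to\mathbb P^1$$
has degree $N_r$, and $\tau^{-1}(0)=Z_r$.

**Definition 3.3.** The *special set* $S_r\subset C_r$ consists of the poles and ramification points of $\tau$, the zeros of $\phi$, the zeros of $b_i^Tv_i$ for $i\le r$, and the points of $Z_{r+1}$. We write $C_r^\circ=C_r\setminus S_r$.

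By Lemma 3.2, the zeros of $F_r(t,\cdot)$ at which $H_r$ is invertible are exactly those lying over points $p\in C_r^\circ$ with $\tau(p)=t$. There are $d$ zeros over each such $p$, and we denote their common value of $\kappa_r$ by $\kappa_r(p)$.

**Lemma 3.4.** $\sum_{q\in S_r}e_q\le3kN$.

*Proof.* For a suitable vector $a$, the form $b_i^T\operatorname{adj}\widetilde P_i(x)a$ is not identically zero on $C_r$. It has degree less than $m_i$ and vanishes wherever $b_i^Tv_i$ does. Since $d,m_i\le m_k$ and $m_kN_r\le N$, each of the $r+3$ kinds of special points other than ramification points has at most $N$ members. The ramification points contribute at most $2\sum(e_q-1)\le2rN$, by (2.1). ∎

### 3.2 Tail Bound

Let $\kappa_r^*(t)$ be the largest value of $\kappa_r(t,y)$ over all zeros $y$ of $F_r(t,\cdot)$.

**Lemma 3.5.** *For every $r\le k$, every fixed $t\in\mathbb C$, and every $u>0$,*
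$$\Pr[\kappa_r^*(t)>u]\le Q^{O(1)}/u .$$

*Proof.* The substitution $\ell_{r+1}\mapsto\ell_{r+1}-t\ell_0$ preserves null sets. So almost surely the zeros lie over $N_r$ points and $J_r$ is invertible at all of them. Let $\lambda\ge1$. We discard three events, each of probability at most $Q^{O(1)}\lambda^{-2}$.

**1. The zeros are not large.** The projective points and their kernels are independent of $\phi$ and the $b_i$. Choose representatives $\bar x,\bar v_i$ with $\|\bar x\|_\infty=\|\bar v_i\|=1$. Then $\|x\|_\infty^d=1/|\phi(\bar x)|$ and $\|v_i\|=1/|b_i^T\bar v_i|$. By (3.2), we may assume $|y|_*\le\lambda$ at every zero.

**2. The next matrix is not nearly singular.** Let $r<k$. The zeros are independent of the $G_{r+1,j}$. By (3.3), one of these matrices appears in $\widetilde P_{r+1}(x)$ with a coefficient of modulus at least $\gamma/(k+1)$. The norms of the rows of an inverse are the reciprocals of the distances from each column to the span of the others. Applying (3.2) to unit normals of these spans, we may assume $\|\widetilde P_{r+1}(x)^{-1}\|_F\le\lambda$ at every zero.

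**3. The zeros move slowly.** Fix a random scalar $\xi$ and a coordinate $y_\alpha$ of $y$, and condition on the other random scalars. The pairs $(\xi,y)$ with $F_r=0$ and $J_r$ invertible form a Riemann surface with local coordinate $\xi$. For $z\in\mathbb C$, let $\nu(z)$ count its points with $y_\alpha=z$ and $\partial y_\alpha/\partial\xi\ne0$. We claim that $\nu(z)\le N^6$.

These points are nonsingular zeros of the square system $(F_r,y_\alpha-z)$, so there are finitely many. At each of them the $\widetilde P_i(x)$ with $i\le r$ have corank one, since $J_r$ is invertible. Choose vectors $a_i$ with $\operatorname{adj}\widetilde P_i(x)a_i\ne0$ at all these points. Near each point we can eliminate
$$v_i=\frac{\operatorname{adj}\widetilde P_i(x)a_i}{b_i^T\operatorname{adj}\widetilde P_i(x)a_i}.$$
The points then become distinct isolated zeros of $k+2$ equations in $(\xi,x)$: the equation $\phi=1$, the $r$ determinants, the $k-r$ linear forms, and $y_\alpha=z$ with its denominator cleared. Each is affine in $\xi$. The product of their degrees is at most $(d+1)(m_k+1)\prod_{i\le k}(m_i+1)\le N^6$, as claimed.

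The density of $\xi$ is at most one, and the real Jacobian of $\xi\mapsto y_\alpha$ is $|\partial y_\alpha/\partial\xi|^2$. Changing variables,
$$\mathbb E\sum_{y:\,|y_\alpha|\le\lambda}\Big|\frac{\partial y_\alpha}{\partial\xi}\Big|^2\le\int_{|z|\le\lambda}\nu(z)\,dA(z)\le\pi\lambda^2N^6 .$$
By Markov's inequality, step 1, and a union bound, we may assume $|\partial y_\alpha/\partial\xi|\le\lambda^2$ for all zeros, all $\alpha$, and all $\xi$.

**4. Conclusion.** We have $\partial y/\partial\xi=-J_r^{-1}\partial F_r/\partial\xi$. For each standard basis vector $e$ in the space of equations, there is a random scalar $\xi$ with $\partial F_r/\partial\xi=we$, where $w$ is one of $x_j^d$, $x_j$, $(v_i)_l$, or $\gamma x_j^{d_i}(v_i)_l$. The indices $j$ and $l$ are at our disposal, so (3.3) lets us take $|w|\ge Q^{-O(1)}$. Hence every column of $J_r^{-1}$ has norm at most $Q^{O(1)}\lambda^2$. Thus $\kappa_r^*(t)\le Q^{O(1)}\lambda^2$ outside an event of probability $Q^{O(1)}\lambda^{-2}$, which is the lemma. ∎

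### 3.3 Shattering

Let $M_0$ be the least power of two above $Q^{c_0}$, where $c_0$ is the constant in the next theorem. For $p\in C_r^\circ$, let $R(p)$ be the largest $\rho\le M_0$ for which $\tau$ has a holomorphic inverse
$$s_p:D(\tau(p),\rho)\to C_r^\circ,\qquad s_p(\tau(p))=p.$$
This measures the distance from $p$ to the special set along its own sheet. Special points on other sheets do not affect it.

**Theorem 3.6.** *For a sufficiently large absolute constant $c_0$, the following hold for all $r$ with probability at least $1-\varepsilon/2$.*

*(a) $\kappa_r^*(0)\le M_0$.*

*(b) If $r<k$ and $\zeta\in Z_{r+1}$, then $|\tau(\zeta)|\le M_0$, and $\|J_r^{-1}\|\le M_0$ at the zeros of $F_r(\tau(\zeta),\cdot)$ over $\zeta$.*

*(c) If $r<k$, $p\in C_r^\circ$, and $|\tau(p)|\le3M_0$, then $\kappa_r(p)\le M_0^9/R(p)^4$.*

Part (c) is the shattering statement. In the region considered, the pseudospectrum $\{\kappa_r\ge1/\epsilon\}$ lies within $Q^{O(1)}\epsilon^{1/4}$ of at most $3kN$ points.

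*Proof.* (a) By Lemma 3.5, $\kappa_r^*(0)\le M_1$ for all $r$ with probability at least $1-\varepsilon/6$, for some $M_1=Q^{O(1)}$.

(b) Neither $F_{r+1}(0,\cdot)$ nor $\kappa^*_{r+1}(0)$ involves $\ell_0$ or $\ell_{r+1}$. Condition on the other random scalars, assume $\kappa_{r+1}^*(0)\le M_1$, and fix a zero over $\zeta$.

Let $A$ be $J_r$ without the row of $\ell_{r+1}-t\ell_0$. Its rows, padded with zeros, are rows of $J_{r+1}$. So $A$ has a right inverse $A^+$ of norm at most $M_1$, and its kernel is spanned by a unit vector $w=(\dot x,\dot v)$. Put
$$u=\dot x-sx,\qquad s=\ell_0(\dot x)/\ell_0(x).$$
From $0=D\phi[\dot x]=D\phi[u]+sd$ we get $\|\dot x\|\le M_1^{O(1)}\|u\|$. The vector $J_{r+1}(0,\dot v,0)$ equals $-A(\dot x,0)$ padded with zeros, so $\|\dot v\|\le M_1^{O(1)}\|\dot x\|$. Since $\|w\|=1$, it follows that $\|u\|\ge M_1^{-O(1)}$.

Apply (3.2) first to $\ell_0$ and then to $\ell_{r+1}$. Except with probability $2\pi Q^{-6}$,
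$$|\ell_0(x)|\ge Q^{-3}\|x\|_\infty,\qquad|\ell_{r+1}(u)|\ge Q^{-3}\|u\|_\infty .$$
The first bound gives $|\tau(\zeta)|\le(k+1)Q^3$. At $t=\tau(\zeta)$, the omitted row $\psi$ of $J_r$ satisfies $\psi w=\ell_{r+1}(u)$. The solution of $Az=f$, $\psi z=g$ is
$$z=A^+f+w\,\frac{g-\psi A^+f}{\psi w},$$
so $\|J_r^{-1}\|\le Q^{O(1)}$. A union bound over the at most $kN$ pairs $(r,\zeta)$ costs less than $\varepsilon/6$.

(c) Lemma 3.5 gives $\mathbb E\,\kappa_r^*(t)^{1/2}\le Q^{O(1)}$ uniformly in $t$. By Fubini's theorem and Markov's inequality, with probability at least $1-\varepsilon/6$,
$$\int_{\mathbb C}\frac{\kappa_r^*(t)^{1/2}}{(1+|t|)^3}\,dA(t)\le M_0\qquad\text{for all }r<k.$$
The disc $D(\tau(p),R(p))$ is simply connected, so we can choose zeros $y(t)$ over $s_p(t)$ holomorphically. Then $\log\kappa_r(t,y(t))$ is a maximum of logarithms of norms of holomorphic maps. Hence $\kappa_r(t,y(t))^{1/2}$ is subharmonic, and the mean value inequality gives
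$$\kappa_r(p)^{1/2}\le\frac{(5M_0)^3M_0}{\pi R(p)^2}.$$
This implies (c) when $c_0$ is large. ∎

The next lemma is the source of the nearly linear running time.

**Lemma 3.7.** *Let $r<k$.*

1. *If $p'=s_p(t')$, then $|R(p')-R(p)|\le|t'-\tau(p)|$.*
2. *Let $\delta>0$ and $L\ge1$. There are $O(L^2kN)$ points $p\in C_r^\circ$ with $\tau(p)\in\delta\mathbb Z[\mathrm i]$, $|\tau(p)|\le2M_0$, and $R(p)\le L\delta$.*

*Proof.* Two holomorphic inverses of $\tau$ on discs that agree at a point agree on the intersection of the discs. Restricting $s_p$ and $s_{p'}$ to smaller discs therefore gives 1.

For 2, if $L\delta\ge M_0$ there are only $O(L^2)$ grid points to consider, each with at most $N$ preimages. Otherwise $R(p)<M_0$. Since $\tau$ is a finite branched covering, $s_p$ extends continuously to the closed disc. Some boundary value $q$ is special, or else $s_p$ would extend to a larger disc. So $|\tau(p)-\tau(q)|\le L\delta$, and $p$ is the endpoint of a lift of the segment $[\tau(q),\tau(p)]$ that starts at $q$ and then stays in $C_r^\circ$. For each $q$ there are $O(L^2)$ choices of the grid point $\tau(p)$, and for each of these at most $e_q$ such lifts. Now sum over $q$ using Lemma 3.4. ∎

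## 4 Searching a Spectral Curve

### 4.1 Motivation

Suppose $Z_r$ is known. To find $Z_{r+1}$, we explore $C_r$ from these points. At a point $p$ we construct a polynomial approximation of the curve on a disc of radius comparable to $R(p)$, and then visit the points above a grid of comparable spacing. Lemma 3.7 bounds the number of points visited. Because the points of $Z_{r+1}$ are special, the discs shrink toward them until Newton's method can finish.

We use the parameters
$$\beta=M_0^{-c_1},\qquad h=\beta^3,\qquad M=64M_0^9/h^4,\qquad K=\lceil c_2\log_2M\rceil=O(\log Q).$$
The absolute constants $c_1$ and $c_2$ are taken sufficiently large, in this order. Exponents written $O(1)$ on $M_0$ or $M$ depend on neither constant. In particular, we choose $c_2$ so that every factor $KM^{O(1)}$ below is at most $2^{K/16}$.

A vector *represents* a point $p$ if it is within $2^{-3K/4}$ of a zero over $p$. Tests are made up to a factor of two: a test $u\le v$ passes if $u\le v/2$ and fails if $u>2v$. A computation that overflows fails its next test.

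### 4.2 Numerical Building Blocks

#### 4.2.1 CORRECT

Inverses are computed by multiplication alone. If $\|A\|,\|A^{-1}\|\le2^K$ and $E=I-4^{-K}A^HA$, then $0\preceq E\preceq(1-16^{-K})I$ and
$$A^{-1}=4^{-K}\prod_{j\ge0}\big(I+E^{2^j}\big)A^H. \tag{4.1}$$
Keeping $5K$ factors leaves an error of at most $2^K\exp(-2^K)$. All powers of $E$ have norm at most one, so rounding errors grow by a factor of at most $2^{O(K)}$.

The routine $\mathbf{CORRECT}_r(t,y)$ computes $X\approx J_r(t,y)^{-1}$ once and takes $3K$ steps $y\leftarrow y-XF_r(t,y)$. It returns the final $y$ together with an approximation of $H_r(t,y)^{-1}$. We check such pairs through the residual
$$g_r(t,y,X)=\big(F_r(t,y),\ I-XH_r(t,y)\big).$$

**Lemma 4.1.** *There is an absolute constant $a$ for which the following hold.*

1. *Let $M_0\le M'\le M$ and $|t|\le M'$. If $y$ is within $(M')^{-a}$ of a zero $y^*$ with $\kappa_r(t,y^*)\le M'$, then the output of $\mathbf{CORRECT}_r$ is within $4^{-K}$ of $(y^*,H_r(t,y^*)^{-1})$.*
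2. *Suppose $|t|,|y|_*,\|X\|_F\le2M$ and $\|g_r(t,y,X)\|\le2^{-7K/8}$. Then $F_r(t,\cdot)$ has exactly one zero $y^*$ within $2^{-K/4}$ of $y$. It satisfies $\kappa_r(t,y^*)\le8M$, and $(y,X)$ is within $\frac12 2^{-3K/4}$ of $(y^*,H_r(t,y^*)^{-1})$.*

*Proof.* For 1, apply Lemma 2.1 at $y^*$. Each step at least halves the error, up to rounding, and $H_r^{-1}$ has Lipschitz constant $M^{O(1)}$ near $y^*$.

For 2, the second part of the residual gives $\|H_r(t,y)^{-1}\|_F\le4M$ and $\|H_r(t,y)^{-1}-X\|_F\le4M\|g_r\|$. Lemma 2.1, applied at $y$, gives a zero within $M^{O(1)}\|g_r\|$ that is unique within distance $M^{-O(1)}$. The stated bounds follow from the choice of $K$. ∎

#### 4.2.2 PATCH

The next routine repeatedly doubles the radius of a local approximation. Extrapolation loses a fixed fraction of the correct digits, and **CORRECT** restores them.

> **Algorithm 1** Local Parametrization (**PATCH**)
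>
> **Input:** $t_0$ with $|t_0|\le2M_0$, and $y_0$ representing a point $p\in C_r^\circ$ with $\tau(p)=t_0$.
>
> **Output:** A radius $\rho(p)$ and polynomials $\widehat y,\widehat X$.
>
> 1. Set $\rho(p)=0$ and $\widehat y\equiv y_0$.
> 2. For $\rho=2^{-K},2^{1-K},\dots,M_0/8$:
>    - For $0\le j<K$, set $t_j=t_0+\rho e^{2\pi\mathrm ij/K}$ and $w_j=\mathbf{CORRECT}_r(t_j,\widehat y(t_j))$.
>    - Interpolate the $w_j$ by a polynomial $(y'(t),X'(t))$ of degree less than $K$ in $(t-t_0)/\rho$.
>    - Exit the loop unless all three tests pass:
>      - (T1) $|y'(t)|_*\le M$ and $\|X'(t)\|_F\le M$ on the circle $|t-t_0|=2\rho$;
>      - (T2) $\|g_r(t_j,y'(t_j),X'(t_j))\|\le2^{-K}$ for all $j$;
>      - (T3) $\|y'(t_0)-y_0\|\le2^{-K/2}$.
>    - Set $(\rho(p),\widehat y,\widehat X)=(\rho,y',X')$.
> 3. Return $\rho(p),\widehat y,\widehat X$.

In (T1), the squared moduli of the coordinates of $x$, and the squared norms of the $v_i$ and of $X'$, are real trigonometric polynomials of degree less than $K$. Once their coefficients are formed, bisection and Sturm's theorem give their maxima to $O(K)$ bits in $K^{O(1)}$ bit operations. All matrices have order $O(kn)$, and $k\le K$. So **PATCH** costs $(T_{\rm MM}(n)+T_{\rm ev})K^{O(1)}$ operations on $O(K)$-bit numbers.

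**Lemma 4.2.** *The output satisfies $\rho(p)\le R(p)$. On $D(t_0,\rho(p))$, the pair $(\widehat y,\widehat X)$ is within $\frac122^{-3K/4}$ of $(y(t),H_r(t,y(t))^{-1})$, where $y(t)$ is a zero over $s_p(t)$ with $\kappa_r\le8M$.*

*Proof.* Suppose the tests pass at radius $\rho$, and let $g(t)=g_r(t,y'(t),X'(t))$. By (T1) and the maximum principle, $|y'|_*$ and $\|X'\|_F$ are at most $2M$ on $D(t_0,2\rho)$. Thus $\|g\|\le M^{O(1)}$ there. By (T2), Lemma 2.2 applies with $\widehat g=0$, $\sigma=1$, and $\Lambda=2$. It gives
$$\|g\|\le KM^{O(1)}2^{-K}\le2^{-7K/8}\qquad\text{on }D(t_0,\rho).$$
Lemma 4.1(2) now provides a zero $y(t)$ near $y'(t)$ for each $t$ in this disc. By uniqueness and the implicit function theorem, $y(t)$ is holomorphic. It lies over $C_r^\circ$ because $H_r$ is invertible. By (T3) and uniqueness, $y(t_0)$ is the zero that $y_0$ approximates. ∎

**Lemma 4.3.** *On the event of Theorem 3.6, if $R(p)\ge h$, then $\rho(p)>R(p)/16$.*

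*Proof.* Let $y(t)$ continue the zero that $y_0$ approximates, and let $w(t)=(y(t),H_r(t,y(t))^{-1})$. On the disc $|t-t_0|\le R(p)/2$ we have $R(s_p(t))\ge h/2$. Theorem 3.6(c) therefore gives $\kappa_r\le M/4$ there.

We show by induction that every radius $\rho\le R(p)/8$ in the loop passes. Suppose the guesses $\widehat y(t_j)$ are within $M^{-a}$ of $y(t_j)$. For $\rho=2^{-K}$ this holds by Cauchy's estimate. Lemma 4.1(1) then gives $\|w_j-w(t_j)\|\le4^{-K}$, so (T2) passes. By Lemma 2.2 with $\sigma=2$ and $\Lambda=4$,
$$\|(y',X')-w\|\le KM^{O(1)}2^{-K}\le2^{-3K/4}\qquad(|t-t_0|\le2\rho).$$
Hence (T1) and (T3) pass, and the guesses for the next radius are within $M^{-a}$. ∎

#### 4.2.3 Recognizing Visited Points

We must recognize a point when it is reached again with different rounding errors or a different root of unity. The matrix $xx^H$ is unaffected by the latter.

**Lemma 4.4.** *Let $|t|\le M$. If zeros $y,y'$ of $F_r(t,\cdot)$ have $\kappa_r\le8M$ and lie over different points, then $\|xx^H-x'x'^H\|\ge M^{-O(1)}$.*

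*Proof.* Call this distance $\eta$, and suppose it is below a sufficiently high power of $1/M$. Write $\approx$ for equality up to $M^{O(1)}\eta$. By (3.3), $x'\approx\sigma x$ for some $|\sigma|=1$. Then $1=\phi(x')\approx\sigma^d$. After multiplying $x$ by a $d$th root of unity, we may therefore assume $x'\approx x$.

The only nonzero blocks of $J_r(t,y)(0,v'-v)$ are $(\widetilde P_i(x)-\widetilde P_i(x'))v_i'$. Hence $v'\approx v$. The injectivity in Lemma 2.1 now gives $y=y'$, a contradiction. ∎

Draw one more random number $\theta$, uniform in $[0,1)$. The *key* of a pair $(t,y)$ consists of $t$ and the integers $\lfloor2^{K/2}z+\theta\rfloor$, where $z$ runs over the real and imaginary parts of the entries of $xx^H$. If any $2^{K/2}z+\theta$ is within $2^{-K/8}$ of an integer, the algorithm aborts.

We form keys only for vectors within $2^{-3K/4}$ of zeros with $\kappa_r\le8M$. The error in $2^{K/2}z$ is then less than $2^{-K/8}$. So, barring an abort, the key equals that of the exact zero. By Lemma 4.4, two keys agree exactly when they belong to the same point. Keys are stored in balanced search trees.

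### 4.3 Search Routine

> **Algorithm 2** Spectral Curve Search (**SWEEP**)
>
> **Input:** $r<k$ and representatives of all points of $Z_r$, for the system $F_r$.
>
> **Output:** Representatives of all points of $Z_{r+1}$, for the system $F_{r+1}$.
>
> 1. Put $(0,y)$ in a queue for each input $y$.
> 2. While the queue is nonempty, remove a pair $(t_0,y_0)$ and compute $[\rho,\widehat y,\widehat X]=\mathbf{PATCH}(t_0,y_0)$. If $\rho\ge h$, *expand* the point as follows.
>    - (i) For each $t\in2^{-8}\rho\,\mathbb Z[\mathrm i]$ with $|t-t_0|<\rho$ and $|t|\le2M_0$, add $(t,\widehat y(t))$ to the queue unless its key has been queued before.
>    - (ii) Let $u$ be a column of largest norm in the block of $\widehat X(t_0)$ that approximates $\widetilde P_{r+1}^{-1}$. Compute $(y,X)=\mathbf{CORRECT}_{r+1}\big(0,(y_0,u/b_{r+1}^Tu)\big)$.
>    - (iii) If $|y|_*,\|X\|_F\le M$ and $\|g_{r+1}(0,y,X)\|\le2^{-K}$, output $y$ unless its key has been output before.

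**Theorem 4.5.** *On the event of Theorem 3.6, all points visited by **SWEEP** belong to a set of size $O(kN\log Q)$ that does not depend on $\theta$. Unless it aborts, **SWEEP** outputs exactly one representative of each point of $Z_{r+1}$.*

*Proof.* By Lemma 4.2 and induction, every queued pair is a valid input to **PATCH**. By Lemma 4.1(2), every output represents a point of $Z_{r+1}$, and the keys exclude repetitions. It remains to count the visited points and to show that no point of $Z_{r+1}$ is missed.

**1. Few points are visited.** Suppose $p$ is expanded with radius $\rho$. Then $R(p)\ge\rho\ge h$, so $R(p)<16\rho$ by Lemma 4.3. Each point $p'$ queued from $p$ lies over the grid of spacing $2^{-8}\rho$ and has $R(p')\le17\rho$. By Lemma 3.7, there are $O(kN)$ such points for each $\rho$. There are $O(\log Q)$ powers of two between $h$ and $M_0$, and there are at most $N$ initial points.

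**2. Paths that avoid the special set are covered.** Say that $q$ is *covered* by an expanded point $p$ if $q\in s_p(D(\tau(p),\rho(p)/2))$. Let $\Gamma$ be a path in $C_r^\circ$ that starts in $Z_r$ and on which $R\ge32h$ and $|\tau|\le M_0+1$. We claim that all of $\Gamma$ is covered.

Its initial point is expanded, by Lemma 4.3, and so covers itself. The covered part of $\Gamma$ is open. Let $q\in\Gamma$ be a limit of covered points. Since only finitely many points are expanded, $q$ lies in the image under $s_p$ of the closed disc of radius $\rho(p)/2$ for some expanded $p$. In particular $R(q)\ge\rho(p)/2$.

Let $t'$ be the point of $2^{-8}\rho(p)\mathbb Z[\mathrm i]$ nearest to $\tau(q)$. Then $p'=s_p(t')$ is visited, and $|t'-\tau(q)|\le R(q)/128$. So $R(p')\ge R(q)/2$, and Lemma 4.3 gives
$$\rho(p')>R(q)/32\ge h .$$
Thus $p'$ is expanded and covers $q$. The covered part of $\Gamma$ is therefore closed as well, and the claim follows.

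**3. Each $\zeta\in Z_{r+1}$ is near an expanded point.** By Theorem 3.6(a), (b) and Lemma 2.1, there is $\beta_0=M_0^{-O(1)}$ with two properties.

- Every $p\in Z_r$ has $R(p)\ge\beta_0$.
- There is an inverse $s_\zeta:D(\tau(\zeta),\beta_0)\to C_r$ of $\tau$ through $\zeta$, and zeros $y(t)$ over it with $\|y(t)-y(\tau(\zeta))\|\le|t-\tau(\zeta)|/\beta_0$.

The $N_r$ maps $s_p$ with $p\in Z_r$ exhaust the fibers over $D(0,\beta_0)$, so this disc contains no point of $\tau(S_r)$. Hence a segment $[0,t]$ passes within $32h$ of a given point of $\tau(S_r)$ only if $t$ lies in a sector of angle $O(h/\beta_0)$. Inside $D(0,2M_0)$, these sectors have total area
$$O(kNM_0^2h/\beta_0)\le M_0^{O(1)}\beta^3<\pi\beta^2 .$$
So we can choose $t_*\in D(\tau(\zeta),\beta)$ outside all of them. Lift $[0,t_*]$ to the path $\Gamma$ ending at $q=s_\zeta(t_*)$. It starts in $Z_r$ and satisfies the hypotheses of step 2. Thus $q$ is covered by an expanded point $p$.

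Since $\zeta$ is special, $R(q)\le\beta$. Therefore $|\tau(p)-t_*|<\rho(p)/2\le R(q)\le\beta$. As $2\beta<\beta_0$, we have $p=s_\zeta(\tau(p))$. The representative $y_0$ of $p$ is thus within $M_0^{O(1)}\beta$ of a zero over $\zeta$.

**4. Expanding that point finds $\zeta$.** Extend this zero to a zero $(x^*,v_1^*,\dots,v_{r+1}^*)$ of $F_{r+1}(0,\cdot)$. Let $x$ belong to the zero over $p$ that $y_0$ approximates. Because $\widetilde P_{r+1}(x^*)$ is singular, the column $u$ in line (ii) has $1/\|u\|\le M_0^{O(1)}\beta$. It also has $\|\widetilde P_{r+1}(x)u\|\le2$. Hence $\bar u=u/\|u\|$ satisfies
$$\|\widetilde P_{r+1}(x^*)\bar u\|\le M_0^{O(1)}\beta .$$
Consider the vector whose last block is $\bar u-(b_{r+1}^T\bar u)v_{r+1}^*$ and whose other blocks vanish. The matrix $J_{r+1}$ maps it to $\widetilde P_{r+1}(x^*)\bar u$ padded with zeros. By Theorem 3.6(a), its norm is at most $M_0^{O(1)}\beta$. It follows that $|b_{r+1}^T\bar u|\ge1/(2M_0)$ and
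$$\big\|u/b_{r+1}^Tu-v_{r+1}^*\big\|\le M_0^{O(1)}\beta .$$
For large $c_1$, the input to $\mathbf{CORRECT}_{r+1}$ is therefore within $M_0^{-a}$ of a zero over $\zeta$. Lemma 4.1(1) applies with $M'=M_0$, and the result passes the tests in line (iii). ∎

## 5 Randomized Multiparameter Diagonalization

### 5.1 Diagonalization Routine

> **Algorithm 3** Randomized Multiparameter Diagonalization (**RMD**)
>
> **Input:** $P_1,\dots,P_k$ with $\|P_i\|\le1$, and $\varepsilon$.
>
> 1. Draw the random scalars and $\theta$, and define $\widetilde P$ by (3.1).
> 2. Compute a representative of the single point of $Z_0$.
> 3. For $r=0,\dots,k-1$, apply **SWEEP** to obtain $Z_{r+1}$ from $Z_r$. Report failure if it aborts or exceeds the bound in Theorem 4.5.
> 4. If the last call outputs $N$ vectors, normalize and return them. Otherwise report failure.

*Proof of Theorem 1.1.* The first assertion follows from (3.1) and Lemma 3.2.

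Assume the event of Theorem 3.6. The matrix $L$ with rows $\ell_1,\dots,\ell_k$ consists of rows of $J_0$, so it has a right inverse of norm at most $M_0$. Line 2 can therefore take a largest column of $I-L^H(LL^H)^{-1}L$, computed by (4.1), and scale it so that $\phi(x)=1$.

By Theorem 4.5, line 3 finds all of $Z_k$ unless a key causes an abort. The exact points whose keys may be formed belong to a set of size $Q^{O(1)}$ that is independent of $\theta$. Each causes an abort with probability $O(k^22^{-K/8})$. The total is at most $\varepsilon/2$, so **RMD** succeeds with probability at least $1-\varepsilon$.

A returned answer is correct even outside the event of Theorem 3.6. Lemma 4.1(2) and the keys certify $N$ distinct eigenvalues, and $\widetilde P$ has no others. By (3.3), the error after normalization is at most $Q^{O(1)}2^{-3K/4}\le\varepsilon/N$.

Finally, $O(k^2N\log Q)$ points are visited in total. Each costs $(T_{\rm MM}(n)+T_{\rm ev})K^{O(1)}$ operations on $O(K)$-bit numbers, and $k\le K=O(\log Q)$. ∎

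*Proof of Corollary 1.2.* Here $T_{\rm ev}=O(k^2n^2)$. ∎

**Remark 5.1.** In the linear case, let $\widetilde\Delta_0,\dots,\widetilde\Delta_k$ be the operator determinants of $\widetilde P$. Almost surely $\widetilde\Delta_0$ is invertible. The $N$ tensors $v_1\otimes\dots\otimes v_k$ are then common eigenvectors of the pencils $(\widetilde\Delta_j,\widetilde\Delta_0)$ with distinct joint eigenvalues [1]. So **RMD** computes, in factored form, a basis that diagonalizes all of these $N\times N$ pencils, and it never forms them.

### 5.2 Forward Error Guarantee and Asymptotic Complexity

Let $(x,v_1,\dots,v_k)$ be a normalized eigenpair of the input $P$, scaled so that $x_j=1$ for some $j$. Put
$$f(x',v')=\big(x_j'-1;\ \ P_i(x')v_i',\ v_i^Hv_i'-1\ \ (i\le k)\big),$$
and define the condition number of the eigenpair to be $\mu=\|Df(x,v)^{-1}\|\ge1$.

**Theorem 5.2.** *There is an absolute constant $c$ with the following property. If $\varepsilon\le(N\mu)^{-c}$ and **RMD** succeeds, then one of its outputs is within $O(k\mu\varepsilon)$ of $(x,v_1,\dots,v_k)$, after each of its vectors is multiplied by a phase.*

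*Proof.* Let $\widetilde f$ be obtained from $f$ by replacing $P$ with $\widetilde P$. At $(x,v)$ we have $\|\widetilde f\|\le\sqrt k\,\varepsilon$ and $\|D\widetilde f-Df\|\le N^{O(1)}\varepsilon$, so $\|D\widetilde f^{-1}\|\le2\mu$. Lemma 2.1 with $B=(N\mu)^{O(1)}$ gives a zero of $\widetilde f$ within $4\sqrt k\,\mu\varepsilon$. This zero is an eigenpair of $\widetilde P$, and normalizing it moves it by $O(k\mu\varepsilon)$. Now apply Theorem 1.1. ∎

Thus all eigenvalues of condition number at most $\mu$ are found at a cost polynomial in $\log\mu$. The rest of the spectrum may be arbitrary, and may even have positive dimension.

For dense polynomial systems of high degree, $T_{\rm ev}$ can itself be comparable to $N$. The next lemma, modeled on [20], removes this obstacle.

**Lemma 5.3.** *Let $f$ be a polynomial in $k$ variables of total degree at most $d$, where $d\ge2$, whose coefficients have $\ell^1$ norm at most one. Let $b\ge k\log_2d$ be an integer and $W=\binom{b+k}{k}$. After $O(d\log d)^kWb^{O(1)}$ bit operations of preprocessing, $f$ can be evaluated at any point of the closed unit polydisc, with error $O(2^{-b})$, in $Wb^{O(1)}$ bit operations.*

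*Proof.* For $|\xi|\le1$ let $\varrho(\xi)=1+1/d-|\xi|$. Take the $O(\log d)$ circles in the closed unit disc on which $\varrho=(9/8)^l/d$ for an integer $l\ge0$. On each, place equally spaced centers, their number being the least power of two above $32d$. Every point of the closed unit disc is within $\varrho(\xi)/4$ of some center $\xi$.

Given $z$ in the polydisc, choose centers $\xi_j$ with $|z_j-\xi_j|\le\varrho(\xi_j)/2$. For $|s|\le2$, the point $\xi+s(z-\xi)$ has coordinates of modulus at most $1+1/d$, so $|f|\le e$ there. By Cauchy's estimate in $s$, the Taylor polynomial of $f$ at $\xi$ of total degree $b$ has error at most $e2^{-b}$ at $z$. It has $W$ terms.

Write $f=\sum_\alpha f_\alpha z^\alpha$. In the variables $(z_j-\xi_j)/\varrho(\xi_j)$, the Taylor coefficient of index $\nu$ is
$$\sum_{\alpha\ge\nu}f_\alpha\prod_j\binom{\alpha_j}{\nu_j}\xi_j^{\alpha_j-\nu_j}\varrho(\xi_j)^{\nu_j}.$$
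Fix $\nu$ and one circle in each coordinate. The values of this coefficient at all the corresponding centers form a $k$-dimensional discrete Fourier transform of size $O(d)^k$. By the binomial theorem, its input has $\ell^1$ norm at most $e$. Each input entry can be computed in $b^{O(1)}$ bit operations, and $O(b)$ bits of accuracy suffice for the fast transform. There are $W\cdot O(\log d)^k$ transforms. We store the results and answer a query by summing $W$ terms. ∎

*Proof of Corollary 1.3.* The working precision is $b=O(k\log d)$ bits, so Theorem 1.1 costs $NT_{\rm ev}\log^{O(1)}N$ bit operations.

If $d\le\sqrt k$, then $k\to\infty$ as $N\to\infty$. Each form has at most $(k+1)^d=2^{o(k)}=N^{o(1)}$ monomials, and direct evaluation suffices.

If $d>\sqrt k$, then $d\to\infty$ as $N\to\infty$. Apply Lemma 5.3 to the $f_i$ and to $d^{-1}\partial f_i/\partial x_l$ in each of the $k+1$ charts $x_j=1$. To evaluate at $x$, use the chart of its largest coordinate. Here
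$$W\le\big(e(b+k)/k\big)^k=O(\log d)^k=N^{o(1)}.$$
So preprocessing costs $N^{1+o(1)}$ bit operations, after which $T_{\rm ev}=N^{o(1)}$. ∎

## 6 Conclusion

Perturbing the input and then searching over a grid remains effective with several spectral parameters, once the complex plane is replaced by a spectral curve. The resulting algorithm solves every multiparameter eigenvalue problem, and every square polynomial system, up to a small backward error. It uses logarithmic precision, and its cost is nearly linear in the number of solutions. Several questions remain.

- **Sharing Work Between Eigenvalues:** For $k=1$, the algorithm of [10] finds $n$ eigenvalues with polylogarithmically many matrix products in total. Can Corollary 1.2 be improved to $n^{k-1}T_{\rm MM}(n)$, up to logarithms?
- **Exact and Deterministic Variants:** Theorem 5.2 depends on a condition number. We do not know whether all isolated roots of an integer system can be approximated in the forward sense in time nearly linear in $N$, or whether the perturbation can be chosen deterministically at the same cost.
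- **Implementation:** The results here are theoretical, and we report no experiments. The constants and the power of the logarithm are large and have not been optimized.
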